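\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Near-Optimal Quantum Algorithms\\ for Matroid Rank and Basis Finding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
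\maketitle

\begin{abstract}
In the basis finding problem, an algorithm may ask which subsets of an
$n$-element matroid are independent, and must output a maximal independent
set. The randomized query complexity is $\Theta(n)$, and speeding up the greedy
algorithm by Grover search gains nothing when the rank is linear in $n$. We show
that the quantum query complexity of finding a basis, and of computing the rank,
is $\widetilde\Theta(\sqrt n)$. More precisely, for a matroid of nullity
$k\ge1$ our algorithm uses $\tO(\sqrt k)$ queries and $\tO(n\sqrt k)$ time, and
$\Omega(\sqrt k)$ queries are necessary. The algorithm extends the adversary
solution for group testing of Ambainis, Belovs, Regev and de Wolf: we prove that
the quantum walk on the $m$-dimensional hypercube, confined to an arbitrary
downward-closed family, can be run for unit time with $O(\sqrt m)$ membership
queries. As applications, we find a maximum-weight basis with $\tO(n^{5/6})$
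queries, and solve matroid intersection up to additive error $\eps n$ with
$\tO(\sqrt n/\eps^{5/2})$ queries.
\end{abstract}

\section{Introduction}

\subsection{Matroids and independence queries}

A matroid is a family of subsets of a ground set, called \emph{independent},
that behaves like the forests of a graph or the linearly independent subsets of
a list of vectors. Its maximal independent sets are its \emph{bases}. They all
have the same size $r$, the \emph{rank}. If there are $n$ elements, then $k=n-r$
is the \emph{nullity}. Finding a basis is the most elementary algorithmic task
for a matroid, and it is a subroutine for harder ones such as matroid
intersection.

A general matroid has no short description, so it is usually given by an
\emph{independence oracle}, which tells whether a queried set is independent.
Classically, the greedy algorithm~\cite{Edm} finds a basis with $n$ queries, and
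this is optimal up to a constant factor. Much work has gone into the number of
\emph{rounds} needed when polynomially many queries can be asked in each round;
see~\cite{KUW,KPS}.

In this paper the oracle may be queried in superposition. Huang, Luo and
Li~\cite{HLL} began the study of matroid problems in this model, and proved
tight or nearly tight bounds for several of them, such as computing the girth
and testing for loops. Matroid connectivity is considered in~\cite{HFL}. The
complexity of finding a basis, or just the rank, has remained undetermined:
the algorithms of~\cite{HLL} obtain the rank from the classical greedy
algorithm.

\subsection{From group testing to confined walks}

Our starting point is \emph{group testing}. Here a set $A$ is hidden, and a
query to $S$ tells whether $S$ meets $A$. Belovs~\cite{Bel} showed that $A$ can
be identified with $O(\sqrt k)$ quantum queries if $|A|\le k$. Ambainis, Belovs,
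Regev and de Wolf~\cite{ABRW} distinguished $|A|\le k$ from $|A|\ge k+d$ with
$O(\sqrt{1+k/d})$ queries, and used this to test juntas. Their construction is
also an ingredient of the optimal junta tester of Bao, Gao and Yao~\cite{BGY}.

The sets that avoid $A$ form a matroid of nullity $|A|$. So these algorithms
compute bases and ranks of very special matroids, those in which every minimal
dependent set is a singleton.

The key idea of~\cite[Section~3.2]{ABRW} is a solution to the dual adversary
bound made of two kinds of vectors. One kind is spread over the sets that avoid
the hidden set, and the other over the sets that meet it in exactly one element.
Their inner products are added up over all set sizes, and the weights are chosen
so that the total is exactly~$1$. These weights come from binomial identities,
which depend on a symmetry that a general matroid does not have. We observe
that the sweep through the set sizes can instead be generated by a differential
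equation, and that the equation makes sense for every downward-closed family.

\begin{quote}
{\bf Confined walk.} Let $\cA\subseteq2^{[m]}$ be closed under taking subsets.
Start the continuous-time quantum walk on the hypercube at $\emptyset$, with all
edges that leave $\cA$ deleted. Given a membership oracle for $\cA$, prepare the
state of the walk at time $t\le1$.
\end{quote}

This evolution is an instance of quantum Zeno dynamics~\cite{FP}. Three of its
properties matter to us.

\paragraph{Low query complexity.}
The generator of the walk can have norm of order $m$, and the walk can move a
constant fraction of the coordinates. Nevertheless $O(\sqrt m)$ queries suffice,
whatever $\cA$ is. The two kinds of vectors of~\cite{ABRW} become the state of
the walk and the part of its derivative that would leave $\cA$. The second
vector can be very long at particular moments. We show that its squared norm is
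$O(m)$ \emph{on average over time}, by a discrete analogue of Rellich's
identity~\cite{Rel}. Adversary arguments in continuous time were used earlier,
for instance in~\cite{BR}.

\paragraph{Guaranteed progress.}
We have no formula for the state of the walk, and interference could conceivably
keep it close to $\emptyset$. We prove that an element enters the walk at
nearly the unconfined rate if a somewhat denser random set is unlikely to block
it. The proof uses the theorem of Park and Pham~\cite{PP} that settled the
Kahn--Kalai conjecture.

\paragraph{Efficient circuits.}
As in~\cite{ABRW}, the adversary solution can be turned into a circuit with a
near-linear number of gates per query. Our circuit is different from theirs. It
uses the catalyst technique of Belovs and Yolcu~\cite{BY}, developed further
in~\cite{BJY}.

\subsection{Basis finding}

We now turn to our main problem.

\begin{quote}
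{\bf Basis finding.} Given an independence oracle for a matroid on $[n]$,
output a basis.
\end{quote}

Besides the greedy algorithm, two simple approaches are available. Binary search
finds the elements to be discarded one at a time, using $O((k+1)\log n)$
classical queries. Grover search finds the elements to be kept one at a time,
using $O(\sqrt{n(r+1)})$ quantum queries, in the manner of the spanning tree
algorithm of D\"urr et al.~\cite{DHHM}. (Lee and Santha~\cite{LS} recently
proved an $O(\sqrt{nr})$ bound for minimum-weight bases in a different model,
where the matroid is known and the weighted elements are queried.) Neither
approach helps when $r$ and $k$ are both linear in $n$. To our knowledge, the
best bounds known for general matroids were $O(n)$ and the $\Omega(\sqrt n)$
that follows from unstructured search. We close this gap up to logarithmic
factors.

\medskip\noindent
{\bf Main theorem (informal).} A basis of a matroid of nullity $k\ge1$ can be
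found with $\tO(\sqrt k)$ quantum queries and in time $\tO(n\sqrt k)$, without
knowing $k$. Every quantum algorithm needs $\Omega(\sqrt k)$ queries. In
particular, the quantum query complexity of basis finding and of computing the
rank is $\widetilde\Theta(\sqrt n)$.
\medskip

Thus, up to logarithmic factors, every matroid is as easy as group testing. The
algorithm maintains an independent set $I$. It divides the other elements into
$m=\Theta(k)$ groups, runs the confined walk on the groups for a random time,
measures, and adds the outcome to $I$. There are two cases.
\begin{enumerate}
\item More than $m$ elements remain. Since the nullity is only $k$, a random set
of groups is likely to block only $O(k)$ of them, and the others enter the walk.
\item At most $m$ elements remain. Each element then has its own critical
density, at which a random set starts to span it. These densities add up to at
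least a constant fraction of the rank that is still missing.
\end{enumerate}
In both cases one step gains, in expectation, an $\Omega(1/\log^2m)$ fraction of
the missing rank. So polylogarithmically many steps suffice.

The theorem also gives sublinear algorithms for two optimization problems. A
maximum-weight basis can be found with $\tO(n^{5/6})$ queries. A common
independent set of two matroids, of size within $\eps n$ of the maximum, can be
found with $\tO(\sqrt n/\eps^{5/2})$ queries, compared with $O(n/\eps^2)$ for
the classical algorithm of Blikstad and Tu~\cite{BT}. We do not claim that
these two bounds are tight.

\subsection{How the paper is organized}

Section~\ref{sec:walk} analyses the confined walk for arbitrary
downward-closed families. Section~\ref{sec:basis} applies it to matroids. These
two sections contain everything needed for the query upper bounds.
Section~\ref{sec:time} gives explicit circuits, and Section~\ref{sec:lower} the
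lower bound.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, $S+i=S\cup\{i\}$ and $S-i=S\setminus\{i\}$.
Logarithms are in base~$2$, and $\tO$ hides factors polylogarithmic in $n\ge2$.
A \emph{$q$-random} subset contains each element independently with probability
$q$. Vectors are real, $z[S]$ is the entry of $z$ indexed by $S$, and $^*$
denotes the transpose.

An \emph{independence system} is a family $\cA\subseteq2^{[m]}$ that contains
$\emptyset$ and is closed under taking subsets. Its \emph{circuits} are the
minimal sets not in $\cA$.

\subsection{Quantum algorithms}

We identify subsets of $[m]$ with basis states of $m$ qubits. The oracle $O$ of
$\cA$ fixes $\ket S$ if $S\in\cA$ and negates it otherwise, and it may be
applied with a control. \emph{Time} means the number of queries and elementary
gates. We use quantum search~\cite{Gro,BBHT} and minimum finding~\cite{DH}. On
$N$ items, both take $O(\sqrt N\log(1/\eta))$ queries for error probability
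$\eta$.

\subsection{Adversary bound}

We need the adversary bound in its form for generating states.

\begin{thm}[Lee, Mittal, Reichardt, \v Spalek and Szegedy~\cite{LMRSS}]
\label{thm:adv}
Let $D\subseteq\{0,1\}^N$, let $\psi_x$ be a unit vector for each $x\in D$, and
let $W\ge1$. Suppose there are vectors $u_{x,j},v_{x,j}$ such that, for all
$x,y\in D$,
\[
1-\ip{\psi_x,\psi_y}=\sum_{j:\,x_j\ne y_j}\ip{u_{x,j},v_{y,j}},\qquad
\sum_j\|u_{x,j}\|^2\le W,\qquad \sum_j\|v_{x,j}\|^2\le W .
\]
Then for every $0<\eps<1/2$ there is a quantum algorithm that makes
$W\cdot\poly(1/\eps)$ queries to $x\in D$ and ends in a state within distance
$\eps$ of $\psi_x\otimes\ket0$.
\end{thm}

\subsection{Matroids}

The following facts can be found in~\cite{Oxl}. A matroid $M$ is an independence
system in which, for independent $S,T$ with $|S|<|T|$, some $i\in T\setminus S$
makes $S+i$ independent. The rank $\rk(S)$ is the largest size of an independent
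subset of $S$, and it is a submodular function. A set $R$ \emph{spans} $i\notin
R$ if $\rk(R+i)=\rk(R)$, or equivalently if $R\supseteq C-i$ for some circuit
$C\ni i$. A \emph{loop} is an element $i$ with $\{i\}$ dependent.

If $I$ is independent, the \emph{contraction} $M/I$ is the matroid on the
remaining elements in which $S$ is independent iff $S\cup I$ is independent in
$M$. It has rank $r-|I|$ and the same nullity as $M$.

\subsection{Thresholds}

We state the Kahn--Kalai conjecture in the form in which we apply it.

\begin{thm}[Park and Pham~\cite{PP}]\label{thm:pp}
There is an absolute constant $\kappa\ge1$ with the following property. Let
$m\ge2$, $Y\subseteq[m]$ and $0<q<1$. Let $\cU\subseteq2^Y$ be closed under
taking supersets, and suppose that a $q$-random subset of $Y$ lies in $\cU$ with
probability at most $1/2$. Then there is a family $\cG\subseteq2^Y$ such that
every set in $\cU$ contains a member of $\cG$, and
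\[
\sum_{G\in\cG}p^{|G|}\le\frac12\qquad\text{for }p=\frac q{\kappa\log m}.
\]
\end{thm}

\section{Confined walks}\label{sec:walk}

Throughout this section $m\ge2$, and $\cA\subseteq2^{[m]}$ is an arbitrary
independence system. Let $\sigma_i$ map $\ket S$ to $\ket{S+i}$ if $i\notin S$,
and to $0$ otherwise. Put
\[
a=\sum_{i\in[m]}\sigma_i,\qquad K=a-a^* .
\]
The matrix $K$ is antisymmetric, $\|K\|\le m$, and $e^{sK}$ rotates every qubit
by the angle $s$. Let $P$ be the projector onto the span of the sets in $\cA$.
For $C\subseteq[m]$, let $\Pi_C$ be the projector onto the span of the supersets
of $C$.

\begin{defn}
The \emph{walk confined to $\cA$} is $\psi(s)=e^{sPKP}\ket\emptyset$. Its
\emph{leak} is $\varphi(s)=(\Id-P)K\psi(s)$.
\end{defn}

So $\psi(s)$ is a unit vector supported on $\cA$, the leak is supported outside
$\cA$, and
\begin{equation}\label{eq:walk}
\psi'=PK\psi=K\psi-\varphi .
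\end{equation}

\begin{exm}[Group testing]
Let $\cA$ consist of the sets that avoid $A$. The qubits in $A$ stay at $\ket0$
and the others rotate freely. Hence $\psi(s)$ is the superposition corresponding
to a $(\sin^2s)$-random subset of $[m]\setminus A$. The leak is supported on the
sets that meet $A$ in exactly one element, and $\|\varphi(s)\|^2=|A|$. Up to the
weights given to the set sizes, these are the two kinds of vectors
in~\cite{ABRW}.
\end{exm}

\subsection{Query complexity}

\begin{thm}\label{thm:walk}
For $0<t\le1$ and $0<\eps<1/2$, the state $\psi(t)$ can be prepared up to
distance $\eps$ with $\sqrt m\cdot\poly(1/\eps)$ queries to $\cA$.
\end{thm}

The cost is governed by the leak, which we bound first. This is the one place
in the proof where downward closure is needed.

\begin{lem}\label{lem:leak}
$\int_0^1\|\varphi(s)\|^2\dd s\le2m$.
\end{lem}

\begin{proof}
Let $X=a+a^*$. Removing an element from a set in $\cA$ gives a set in $\cA$, so
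$(\Id-P)a^*\psi=0$. Therefore $\varphi=(\Id-P)a\psi=(\Id-P)X\psi$, and
$\ip{X\psi,\varphi}=\|\varphi\|^2$. Operators on different qubits commute, so
\[
\ip{X\psi,K\psi}=\|a\psi\|^2-\|a^*\psi\|^2
=\sum_i\ip{\psi,(\sigma_i^*\sigma_i-\sigma_i\sigma_i^*)\psi}\le m .
\]
By~\eqref{eq:walk},
\[
\frac12\frac{\mathrm d}{\mathrm ds}\ip{\psi,X\psi}
=\ip{X\psi,K\psi}-\ip{X\psi,\varphi}\le m-\|\varphi\|^2 .
\]
Integrate over $[0,1]$. As $\ip{\psi,X\psi}$ is $0$ at $s=0$ and at least $-m$
at $s=1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
We apply Theorem~\ref{thm:adv}. The inputs are the independence systems on
$[m]$, with one input bit for each $S\subseteq[m]$. Take two inputs $\cA$ and
$\cB$. When we differentiate $\ip{\psi_\cA,\psi_\cB}$ using~\eqref{eq:walk}, the
two terms containing $K$ cancel by antisymmetry. Both walks start at
$\ket\emptyset$, so
\begin{equation}\label{eq:gram}
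1-\ip{\psi_\cA(t),\psi_\cB(t)}
=\sum_{S\subseteq[m]}\int_0^t
\bigl(\varphi_\cA(s)[S]\,\psi_\cB(s)[S]+\psi_\cA(s)[S]\,\varphi_\cB(s)[S]\bigr)\dd s .
\end{equation}
The first product vanishes unless $S\in\cB\setminus\cA$, and the second unless
$S\in\cA\setminus\cB$. So only the bits on which the two inputs differ
contribute.

Let $\lambda=m^{1/4}$, and define vectors in $L^2([0,t],\mathbb R^2)$ by
\[
u_{\cA,S}(s)=\bigl(\lambda^{-1}\varphi_\cA(s)[S],\ \lambda\psi_\cA(s)[S]\bigr),\qquad
v_{\cA,S}(s)=\bigl(\lambda\psi_\cA(s)[S],\ \lambda^{-1}\varphi_\cA(s)[S]\bigr).
\]
There are finitely many of them, so they lie in a finite-dimensional space. The
term of $S$ in~\eqref{eq:gram} equals $\ip{u_{\cA,S},v_{\cB,S}}$. By
Lemma~\ref{lem:leak},
\[
\sum_S\|u_{\cA,S}\|^2=\sum_S\|v_{\cA,S}\|^2
=\lambda^2t+\lambda^{-2}\int_0^t\|\varphi_\cA(s)\|^2\dd s\le3\sqrt m .\qedhere
\]
\end{proof}

\subsection{Progress of the walk}

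If $\psi(t)$ is measured, the outcome contains $C$ with probability
$\|\Pi_C\psi(t)\|^2$. We bound this probability from above for all $C$, and then
from below for suitable singletons.

\begin{lem}\label{lem:growth}
Suppose $z(s)$ is supported on $\cA$ and satisfies $z'=PKz+f$. Then for every
$C\subseteq[m]$,
\[
\|\Pi_Cz(t)\|\le\|\Pi_Cz(0)\|+\int_0^t\Bigl(\sum_{j\in C}\|\Pi_{C-j}z(s)\|+\|\Pi_Cf(s)\|\Bigr)\dd s .
\]
In particular, $\|\Pi_C\psi(t)\|\le t^{|C|}$.
\end{lem}

\begin{proof}
Let $K_0=\sum_{j\notin C}(\sigma_j-\sigma_j^*)$. Then
$\Pi_CK=K_0\Pi_C+\sum_{j\in C}\sigma_j\Pi_{C-j}$. The diagonal projectors $P$
and $\Pi_C$ commute, and $z=Pz$, so
\[
(\Pi_Cz)'=PK_0P\,(\Pi_Cz)+P\sum_{j\in C}\sigma_j\Pi_{C-j}z+\Pi_Cf .
\]
The antisymmetric matrix $PK_0P$ generates a norm-preserving evolution, so
variation of constants gives the inequality. The last statement follows by
induction on $|C|$: it is clear for $C=\emptyset$, and otherwise
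$\Pi_C\psi(0)=0$ and $\int_0^t|C|s^{|C|-1}\dd s=t^{|C|}$.
\end{proof}

In the terminology of~\cite{FKNP}, the outcome of the measurement is
$t^2$-spread. This is what allows us to use Theorem~\ref{thm:pp}.

\begin{defn}
A set $R\subseteq[m]-i$ \emph{blocks} $i$ if $R\supseteq C-i$ for some circuit
$C\ni i$. The element $i$ is \emph{$q$-safe} if a $q$-random subset of $[m]-i$
blocks it with probability at most $1/2$.
\end{defn}

\begin{lem}\label{lem:progress}
Let $0<q<1$ and $t^2=q/(32\kappa\log m)$. If $i$ is $q$-safe, then
$\|\Pi_{\{i\}}\psi(t)\|^2\ge t^2/4$.
\end{lem}

\begin{proof}
We compare $\psi$ with a more tightly confined walk in which qubit $i$ rotates
freely. Apply Theorem~\ref{thm:pp} to the family of sets that block $i$. We get
$\cG\subseteq2^{[m]-i}$ with $\sum_{G\in\cG}(32t^2)^{|G|}\le1/2$. In particular
$\emptyset\notin\cG$. Since $c^2\,32^{-c}\le1/32$ for all integers $c\ge1$,
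\begin{equation}\label{eq:cover}
\sum_{G\in\cG}|G|^2\,t^{2|G|}\le\frac1{64}.
\end{equation}
Let $\cB$ consist of the sets in $\cA$ that contain no member of $\cG$. This is
an independence system. Let $P_\cB$ be its projector and $\chi$ its walk.

Suppose $S\in\cB$ and $i\notin S$. Then $S$ does not block $i$, so $S+i$
contains no circuit of $\cA$. It contains no member of $\cG$ either, because
those avoid $i$. Hence $S+i\in\cB$. So membership in $\cB$ does not depend on
$i$, the projector $P_\cB$ acts trivially on qubit $i$, and
\begin{equation}\label{eq:free}
\|\Pi_{\{i\}}\chi(t)\|=\sin t\ge 3t/4 .
\end{equation}

The difference $z=\psi-\chi$ is supported on $\cA$ and satisfies $z(0)=0$ and
\[
z'=PKz+f,\qquad\text{where } f=(P-P_\cB)K\chi .
\]
The vector $f$ is supported on $\cA\setminus\cB$. Let $T\in\cA\setminus\cB$, and
fix some $G\in\cG$ with $G\subseteq T$. The vector $\chi$ vanishes on all
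supersets of $G$, so $f[T]=\sum_{j\in G}\chi[T-j]$. By Cauchy--Schwarz,
$f[T]^2\le|G|\sum_{j\in G}\chi[T-j]^2$.

Now let $D=\emptyset$ or $D=\{i\}$, and let $s\le t$. We sum the last inequality
over $T\supseteq D$, and apply Lemma~\ref{lem:growth} to the walk $\chi$. The
sets $D$ and $G$ are disjoint, so~\eqref{eq:cover} gives
\[
\|\Pi_Df(s)\|^2\le\sum_{G\in\cG}|G|\sum_{j\in G}\|\Pi_{(G-j)\cup D}\,\chi(s)\|^2
\le\sum_{G\in\cG}|G|^2\,t^{2(|G|-1+|D|)}\le\frac{t^{2|D|-2}}{64}.
\]
That is, $\|f(s)\|\le1/(8t)$ and $\|\Pi_{\{i\}}f(s)\|\le1/8$.

Finally we apply Lemma~\ref{lem:growth} to $z$. With $C=\emptyset$ it gives
$\|z(s)\|\le1/8$ for $s\le t$. With $C=\{i\}$ it then gives
$\|\Pi_{\{i\}}z(t)\|\le t/4$. Together with~\eqref{eq:free}, this shows
$\|\Pi_{\{i\}}\psi(t)\|\ge t/2$.
\end{proof}

\section{Quantum algorithm for basis finding}\label{sec:basis}

In this section we prove the query bound of the main theorem, and then derive
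its applications.

\begin{thm}\label{thm:main}
Let $0<\eta<1/2$. There is a quantum algorithm that, given an independence
oracle for a matroid $M$ on $[n]$ of unknown nullity $k$, with probability at
least $1-\eta$ outputs a basis after $\tO(\sqrt{k+1}\,\log(1/\eta))$ queries.
\end{thm}

For a power of two $m\ge8$, put
\[
L=\log(2m),\qquad \beta=\frac1{128\kappa L\log m},\qquad \rho=\frac\beta8 .
\]

\medskip\hrule\smallskip\noindent
{\bf Algorithm 1} (Basis finding). Set $I=\emptyset$. For $m=8,16,32,\dots$, up
to the first value that is at least $8n$:
\begin{enumerate}\itemsep0pt
\item Run Subroutine 1.1 a total of $\lceil(4/\rho)\ln(2n/\eta)\rceil$ times.
\item If $n-|I|\le m$, search for $e\notin I$ with $I+e$ independent, with error
probability at most $\eta/(2\log n+4)$. Check any candidate with one query. If
no such $e$ is found, output $I$ and stop.
\end{enumerate}
If the loop ends, output $I$.
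\smallskip\hrule\smallskip\noindent
{\bf Subroutine 1.1} (Growing $I$).
\begin{enumerate}\itemsep0pt
\item Partition $[n]\setminus I$ into groups $E_1,\dots,E_m$, possibly empty,
whose sizes differ by at most one. Write $E_J=\bigcup_{j\in J}E_j$, and let
$\cA=\{J\subseteq[m]: I\cup E_J\text{ is independent}\}$.
\item Choose $q\in\{2^{-1},\dots,2^{-L}\}$ uniformly at random, and let
$t^2=q/(32\kappa\log m)$.
\item Prepare the state $\psi(t)$ of the walk confined to $\cA$, up to distance
$\sqrt\rho/2$. Measure it, obtaining a set $J$.
\item Query $I\cup E_J$. If it is independent, replace $I$ by $I\cup E_J$.
\end{enumerate}
\hrule\medskip

The set $I$ is always independent, and a query to $\cA$ costs one query to $M$.
Let $n'=n-|I|$ and $r'=r-|I|$ be the size and the rank of $M/I$. The next two
lemmas find safe groups in the two cases mentioned in the introduction.

\begin{lem}\label{lem:many}
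If $m\ge8k$, then at least $m/2$ elements of $[m]$ are $\frac12$-safe in $\cA$.
\end{lem}

\begin{proof}
Let $\nu(J)=|E_J|-\rk_{M/I}(E_J)$. This function is nonnegative and
supermodular, $\nu([m])=k$, and $J\in\cA$ iff $\nu(J)=0$. It is also monotone.
If $R$ blocks $i$ by way of the circuit $C$, then
\[
\nu(R+i)-\nu(R)\ge\nu(C)-\nu(C-i)\ge1 .
\]
Let $R$ be a uniformly random subset of $[m]$. It avoids $i$ with probability
$1/2$, and is then a $\frac12$-random subset of $[m]-i$. So if $i$ is not
$\frac12$-safe, then $\mathbb E[\nu(R+i)-\nu(R)]>1/4$. On the other hand,
supermodularity gives
\[
\sum_{i\in[m]}\bigl(\nu(R+i)-\nu(R)\bigr)\le\nu([m])-\nu(R)\le k
\]
for every $R$. Hence at most $4k\le m/2$ elements fail to be $\frac12$-safe.
\end{proof}

If $n'\le m$, the nonempty groups are singletons, which we identify with the
elements of $M/I$. The circuits of $\cA$ are then those of $M/I$, and blocking
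is the same as spanning. The following proof uses the greedy algorithm in random
order, a standard device in matroid sampling~\cite{Kar}.

\begin{lem}\label{lem:few}
Suppose $n'\le m$. Every non-loop $i$ of $M/I$ is $2^{-L}$-safe. If $q_i$ is the
largest $q\in\{2^{-1},\dots,2^{-L}\}$ for which $i$ is $q$-safe, then
$\sum_iq_i\ge r'/4$.
\end{lem}

\begin{proof}
Let $h_i(q)$ be the probability that a $q$-random subset of the other elements
does not span $i$. It is non-increasing in $q$, and $i$ is $q$-safe iff
$h_i(q)\ge1/2$. A $2^{-L}$-random set is empty with probability at least
$1-m2^{-L}=1/2$, which proves the first statement.

Give the elements independent uniform arrival times in $[0,1]$, and keep an
element iff the earlier ones do not span it. The elements kept form a basis,
and loops are never kept. Taking expectations,
\[
r'=\sum_{i\text{ non-loop}}\int_0^1h_i(q)\dd q .
\]
It remains to bound each integral by $4q_i$. This is clear if $q_i=1/2$.
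Otherwise $h_i(2q_i)<1/2$. The union of $j$ independent $2q_i$-random sets is a
$q'$-random set for some $q'\le2jq_i$, and it spans $i$ if any one of the $j$
sets does. Hence $h_i(q)\le2^{-j}$ whenever $2jq_i\le q\le1$, and the integral
is at most $2q_i\sum_{j\ge0}2^{-j}=4q_i$.
\end{proof}

\begin{lem}\label{lem:step}
If $m\ge8k$, then Subroutine 1.1 adds at least $\rho r'/4$ elements to $I$ in
expectation.
\end{lem}

\begin{proof}
We may assume $r'>0$. Suppose first that $\psi(t)$ is prepared exactly. Each
value $q$ is chosen with probability $1/L$. So by Lemma~\ref{lem:progress}, a
group that is $q$-safe for one of these values belongs to $J$ with probability
at least $\beta q$.

If $n'>m$, every group has at least $n'/(2m)$ elements, and
Lemma~\ref{lem:many} gives
\[
\mathbb E|E_J|\ge\frac\beta2\cdot\frac m2\cdot\frac{n'}{2m}\ge\rho r' .
\]
If $n'\le m$, Lemma~\ref{lem:few} gives
$\mathbb E|E_J|\ge\beta\sum_iq_i\ge\rho r'$.

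Now we account for the error. Let $g(J)=|E_J|/r'$ for $J\in\cA$, and $g(J)=0$
otherwise. Then $0\le g\le1$, and $r'g(J)$ is the number of elements added. As a
function of the $L$ states that are measured, the quantity $\sqrt{\mathbb
E\,g(J)}$ is a seminorm, bounded by the largest of their norms. It is at least
$\sqrt\rho$ for the exact states. Hence it is at least $\sqrt\rho/2$ for the
states actually prepared.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m^*$ be the first value of $m$ in the loop with $m\ge8k$, so that
$m^*\le16(k+1)$. The loop has at most $\log n+2$ iterations. Hence, with
probability at least $1-\eta/2$, no search overlooks an element that extends
$I$. In that event, any set output in Step~2 is a basis.

Suppose the algorithm reaches $m^*$. By Lemma~\ref{lem:step}, each call to the
subroutine multiplies the expectation of $r'$ by at most $1-\rho/4$. After
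Step~1 this expectation is at most $n\cdot\eta/(2n)$. So $I$ is a basis with
probability at least $1-\eta/2$. If it is, then $n-|I|=k\le m^*$, and Step~2
outputs it.

By Theorem~\ref{thm:walk}, one call to the subroutine costs $\sqrt m\polylog m$
queries. Step~2 searches among at most $m$ elements. Summing over $m\le m^*$
gives the stated bound.
\end{proof}

Note that the algorithm never makes more than $\tO(\sqrt n\log(1/\eta))$
queries. Below we take $\eta$ to be a small enough inverse polynomial in $n$
that all calls succeed together with high probability.

\subsection{Weights and matroid intersection}

Here the weights of the elements are known, and only independence queries are
counted.

\begin{thm}\label{thm:weights}
A maximum-weight basis can be found with bounded error using
\begin{itemize}\itemsep0pt
\item[(a)] $\tO(\sqrt{nW})$ queries, if the weights take at most $W$ distinct
values;
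\item[(b)] $\tO(n^{5/6})$ queries, for arbitrary weights.
\end{itemize}
\end{thm}

\begin{proof}
Sort the elements by decreasing weight, and cut the list into consecutive blocks
$F_1,\dots,F_\ell$. Let $M_j$ be the matroid obtained by contracting a basis of
$F_1\cup\dots\cup F_{j-1}$ and restricting to $F_j$. It does not depend on which
basis is contracted. By the correctness of the greedy algorithm, a union of
maximum-weight bases of $M_1,\dots,M_\ell$ is a maximum-weight basis of $M$.
Using Theorem~\ref{thm:main} on one block after another, we can find
\emph{some} basis $B_j$ of each $M_j$ with
$\sum_j\tO(\sqrt{|F_j|})=\tO(\sqrt{n\ell})$ queries. Taking the blocks to be the
weight classes proves~(a).

For~(b), break ties in a fixed way, and take $\ell=O(n^{2/3})$ blocks of size at
most $b=\lceil n^{1/3}\rceil$. Finding the $B_j$ costs $\tO(n^{5/6})$ queries.
We now improve all of them at the same time.

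Suppose $B'_j\subseteq F_j$ and $|B'_j|=|B_j|$ for all $j$. Then
$\bigcup_jB'_j$ is independent iff every $B'_j$ is a basis of $M_j$. Indeed, if
the union is independent, then each $B'_1\cup\dots\cup B'_j$ has the right size
to be a basis of $F_1\cup\dots\cup F_j$; the converse is immediate.

Call $j$ \emph{good} if $B'_j$ is a basis of $M_j$. For $J\subseteq[\ell]$, it
follows that $\bigcup_{j\in J}B'_j\cup\bigcup_{j\notin J}B_j$ is independent iff
all $j\in J$ are good. This is the oracle of a matroid on $[\ell]$ whose only
basis is the set of good indices. So Theorem~\ref{thm:main} finds all the good
indices with $\tO(\sqrt\ell)$ queries. Run this procedure coherently, copy its
answer, and run it backwards. Up to inverse polynomial error, we have then made
one quantum query of the form ``is $B'_j$ a basis of $M_j$?'' for every $j$
simultaneously.

For a single block, go through the elements $e\in F_j$. If $e\notin B_j$, use
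minimum finding to look for the lightest $e'\in B_j$ such that $B_j-e'+e$ is a
basis of $M_j$. Make the exchange if $e'$ exists and is lighter than $e$. This
deletes the lightest element of the unique circuit in $B_j+e$. So $B_j$ remains
the maximum-weight basis among its initial elements and those examined so far,
and at the end it is optimal. One block needs $\tO(b^{3/2})$ queries of the above
form. Running the $\ell$ blocks in lockstep costs
$\tO(b^{3/2}\sqrt\ell)=\tO(n^{5/6})$ queries to $M$.
\end{proof}

\begin{cor}
Let $1/n\le\eps<1$. Given independence oracles for two matroids on $[n]$, a
common independent set whose size is within $\eps n$ of the maximum can be found
with bounded error using $\tO(\sqrt n/\eps^{5/2})$ queries.
\end{cor}

\begin{proof}
Let $r^*$ be the maximum size. The auction algorithm of Blikstad and
Tu~\cite[Section~3]{BT}, with parameters $\eps'$ and $\Delta$, returns a common
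independent set of size at least $r^*-\eps'r^*-\Delta$ after
$O(n/(\eps'\Delta))$ iterations. It accesses the matroids only to compute one
maximum-weight basis of each, at the start and in each iteration. Its weights
are integers of absolute value $O(1/\eps')$, and ties are broken in favour of
the previous basis, which at most doubles the number of distinct values. Take
$\eps'=\eps/2$ and $\Delta=\eps n/2$, and use Theorem~\ref{thm:weights}(a).
\end{proof}

\section{Efficient implementation}\label{sec:time}

Theorem~\ref{thm:adv} says nothing about gates. We now give explicit circuits
for the confined walk. This also provides a second proof of
Theorem~\ref{thm:walk}, which does not use Theorem~\ref{thm:adv}.

\begin{thm}\label{thm:time}
For $0<t\le1$ and $0<\eps<1/2$, the state $\psi(t)$ can be prepared up to
distance $\eps$ with $O(\sqrt m/\eps^2)$ queries to $\cA$ and
$m\polylog(m/\eps)$ elementary gates per query.
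\end{thm}

In Subroutine 1.1 we have $1/\eps^2=O(\log^2m)$, and the set $I\cup E_J$ can be
computed from $J$ with $O(n)$ gates. Algorithm~1 makes $O(\log^2m\log(n/\eta))$
calls for each $m$. Thus the proof of Theorem~\ref{thm:main} gives the
following.

\begin{cor}
With probability at least $1-\eta$, Algorithm 1 outputs a basis after
\[
O\bigl(\sqrt{k+1}\,\log^4(k+2)\,\log(n/\eta)\bigr)
\]
queries. For constant $\eta$ it then takes time $\tO(n\sqrt{k+1})$.
\end{cor}

\subsection{Proof of Theorem~\ref{thm:time}}

We build a one-query unitary that performs the whole walk when it is supplied
with a certain extra vector, which it returns unchanged. Then we remove that
vector as in~\cite{BY,BJY}.

\paragraph{Discretizing time.}
Let $N\ge m^3$ be a power of two, to be chosen later. Put $\delta=t/N$,
$t_j=j\delta$ and $\tau=(\delta\sqrt m)^{1/2}<1$. Let $\xi(s)=e^{-sK}\psi(s)$.
By~\eqref{eq:walk}, $\xi'(s)=-e^{-sK}\varphi(s)$. We have
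$\|\varphi\|\le m$ and $\|\varphi'\|\le m^2$, so $\|\xi'\|\le m$ and
$\|\xi''\|\le2m^2$.

Write $\xi_j=\xi(t_j)$ and $\xi'_j=\xi'(t_j)$. These two vectors are orthogonal.
The operator $O_j=e^{-t_jK}Oe^{t_jK}$ fixes $\xi_j$ and negates $\xi'_j$. For
$0\le j<N$, define
\[
x_j=\tau\,\frac{\xi_j+\xi_{j+1}}2+\frac{\xi_{j+1}-\xi_j}{2\tau},\qquad
y_j=\tau\,\frac{\xi_j+\xi_{j+1}}2-\frac{\xi_{j+1}-\xi_j}{2\tau}.
\]
By Taylor's theorem, $x_j$ and $y_j$ equal
$\tau\xi_j\pm\frac\delta{2\tau}\xi'_j$ up to an error of norm
$O(\delta^{3/2}m^2)$. Hence
\begin{equation}\label{eq:flip}
\|O_jy_j-x_j\|=O(\delta^{3/2}m^2).
\end{equation}
The function $\|\varphi\|^2$ is $2m^3$-Lipschitz, so Lemma~\ref{lem:leak} gives
$\delta\sum_j\|\varphi(t_j)\|^2=O(m)$. Therefore $y=\sum_j\ket j\otimes y_j$
satisfies
\begin{equation}\label{eq:cat}
\|y\|^2=O\Bigl(N\tau^2+\frac{\delta^2}{\tau^2}\sum_j\|\varphi(t_j)\|^2+N\delta^3m^4\Bigr)=O(\sqrt m).
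\end{equation}

\paragraph{A one-query unitary.}
For $0<\gamma<1$, let
\[
G(\gamma)=\begin{pmatrix}\gamma&\sqrt{1-\gamma^2}\\ \sqrt{1-\gamma^2}&-\gamma\end{pmatrix},
\]
and put $c=(1-\tau^2)/(1+\tau^2)$. Then $(1-c)/\sqrt{1-c^2}=\tau$ and
$(1+c)/\sqrt{1-c^2}=1/\tau$. From these identities one checks that $G(c)$ maps
the pair $(\xi_j,x_j)$ to the pair $(\xi_{j+1},y_j)$.

Introduce a clock register with basis $\ket\star,\ket0,\dots,\ket{N-1}$. Let $V$
act on the clock by applying $G(c)$ to the pair $(\ket\star,\ket j)$ for
$j=0,\dots,N-1$ in this order. Then
\[
V\Bigl(\ket\star\otimes\xi_0+\sum_j\ket j\otimes x_j\Bigr)=\ket\star\otimes\xi_N+y .
\]
Let $\widehat O$ apply $O_j$ when the clock is $\ket j$, and do nothing when it
is $\ket\star$. This takes one controlled query. By~\eqref{eq:flip}, the unitary
$U=V\widehat O$ satisfies
\begin{equation}\label{eq:trans}
\bigl\|U(\ket\star\otimes\xi_0+y)-(\ket\star\otimes\xi_N+y)\bigr\|
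=O(\sqrt N\delta^{3/2}m^2)=O(m^2/N).
\end{equation}

\paragraph{Removing the extra vector.}
Replace $\ket\star$ by $T$ orthogonal copies $\ket{\star_1},\dots,\ket{\star_T}$.
Let $U_h$ act as $U$ with $\ket{\star_h}$ in the role of $\ket\star$, and as the
identity on the other copies. Let $\ket\omega=T^{-1/2}\sum_h\ket{\star_h}$.
Applying~\eqref{eq:trans} $T$ times, each scaled by $T^{-1/2}$, we see that
$U_T\cdots U_1$ maps
\[
\ket\omega\otimes\xi_0+y/\sqrt T\quad\text{to}\quad\ket\omega\otimes\xi_N+y/\sqrt T
\]
up to an error of $O(\sqrt Tm^2/N)$. Omitting $y/\sqrt T$ on both sides adds at
most $2\|y\|/\sqrt T$ to the error. By~\eqref{eq:cat}, we can choose powers of
two $T=O(\sqrt m/\eps^2)$ and $N=\poly(m/\eps)$ so that the total error is at
most $\eps/2$.

The algorithm prepares $\ket\omega\otimes\ket\emptyset=\ket\omega\otimes\xi_0$,
applies $U_1,\dots,U_T$, and finally applies $e^{tK}$, which maps $\xi_N$ to
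$\psi(t)$. It makes $T$ queries.

\paragraph{Counting gates.}
Conditioned on the clock value $j$, the operators $e^{\pm t_jK}$ consist of
$O(m\log N)$ controlled one-qubit rotations, one for each qubit and each bit of
$j$. By Claim~\ref{clm:V} below, $V$ takes $\polylog(m/\eps)$ gates.
Approximating the rotations in a fixed universal gate set, to total error
$\eps/2$, costs another polylogarithmic factor. This proves the theorem.\qed

\subsection{Implementation of $V$}

\begin{clm}\label{clm:V}
Let $N=2^h$. Then $V=B^{-1}\,G(c^N)\,A$, where $G(c^N)$ acts on the pair
$(\ket\star,\ket0)$. The orthogonal matrices $A$ and $B$ fix $\ket\star$, and
each consists of $h$ controlled one-qubit gates on the binary expansion of $j$.
\end{clm}

\begin{proof}
We use induction on $h$, the case $h=0$ being trivial. Let $\gamma=c^N$. The
matrix $V$ for $2N$ steps is the matrix for $N$ steps on the first half of the
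clock values, followed by the same matrix on the second half. Operations
confined to one half commute with operations on $\ket\star$ and the other half.
So by the induction hypothesis the product equals
\[
(B^{-1}\oplus B^{-1})\;Q\;(A\oplus A),
\]
where $Q$ applies $G(\gamma)$ first to $(\ket\star,\ket0)$ and then to
$(\ket\star,\ket N)$. The matrices $A\oplus A$ and $B\oplus B$ use the same
gates as $A$ and $B$, ignoring the new top bit.

On the span of $\ket\star,\ket0,\ket N$, the matrix $Q$ is orthogonal, with
top-left entry $\gamma^2$. The rest of its first row is proportional to
$(\gamma,1)$, and the rest of its first column to $(1,\gamma)$. Multiply $Q$ on
the right and on the left by rotations of the span of $\ket0,\ket N$, so that its
first row and its first column both become $(\gamma^2,\sqrt{1-\gamma^4},0)$. By
orthogonality the result is $G(\gamma^2)\oplus(\pm1)$, and the sign can be
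absorbed into the left factor. Each of the two factors is a gate on the top bit,
controlled on the lower $h$ bits being zero. Appending them to $A$ and $B$
completes the induction.
\end{proof}

\section{Quantum lower bound for basis finding}\label{sec:lower}

The matching lower bound already holds for group testing instances. It is the
reduction from unstructured search in~\cite[Section~3.2]{ABRW}, which we repeat
in the language of matroids.

\begin{prp}
Let $1\le k<n$. Finding a basis of an $n$-element matroid of nullity $k$
requires $\Omega(\sqrt k)$ quantum queries and $\Omega(k)$ randomized queries.
The same bounds hold for deciding whether the nullity is $k$ or $k+1$.
\end{prp}

\begin{proof}
For $0\le i\le k+1$, let $M_i$ be the matroid on $[n]$ whose independent sets
are those that avoid $[k+1]-i$. Its nullity is $k+1$ if $i=0$, and $k$
otherwise. The answer to a query $S$ can depend on $i$ only if $S\cap[k+1]$ is a
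singleton $\{j\}$, and then it tells whether $i=j$. So an independence query can
be simulated by one query to a search problem on $k+1$ items with at most one
marked item. For $i\ge1$, the basis of $M_i$ reveals the marked item, and the
nullity tells whether there is one. Both tasks need $\Omega(\sqrt k)$ quantum
queries~\cite{BBBV} and $\Omega(k)$ randomized queries.
\end{proof}

Together with Theorem~\ref{thm:main}, this gives the following.

\begin{thm}
The bounded-error quantum query complexity of finding a basis of an $n$-element
matroid, and of computing its rank, is $\widetilde\Theta(\sqrt n)$.
\end{thm}

\section{Conclusion and open problems}

We have shown that the quadratic quantum speedup for group testing extends to
all matroids. The adversary solution behind it generalizes to a walk confined to
any downward-closed family, and for matroids a few short runs of this walk
produce a basis. We leave the following questions open.

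\begin{enumerate}
\item {\bf Logarithmic factors.} Do $O(\sqrt n)$ queries suffice? For group
testing they do~\cite{Bel}. We lose factors in Theorem~\ref{thm:pp}, in guessing
$q$, in the precision of the walk, and by restarting it.

\item {\bf Arbitrary weights.} Our bounds for a maximum-weight basis are
$\Omega(\sqrt n)$ and $\tO(n^{5/6})$. The difficulty is that a query which fails
to span the heavier elements no longer tests the lighter ones in the right
contraction.

\item {\bf General independence systems.} Section~\ref{sec:walk} does not use
the exchange property, but Lemmas~\ref{lem:many} and~\ref{lem:few} do. What is
the quantum query complexity of finding a maximal set in an arbitrary
independence system?
\end{enumerate}

\end{document}
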